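\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\AA{{\mathbb A}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\KK{{\mathbb K}}
\def\GG{{\mathbb G}}
\def\OO{{\mathcal O}}
\newcommand{\pa}{\pi^{\mathrm{alg}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\wind}{wd}
\DeclareMathOperator{\diag}{diag}

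\begin{document}

\title[Rectifiability of polynomial embeddings]{Undecidability of rectifiability for polynomial embeddings of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a polynomial embedding $\AA^{n-2}\to\AA^n$ with rational coefficients, we ask whether a polynomial automorphism of $\AA^n$ makes it linear. We prove that for every sufficiently large $n$ no algorithm answers this question over $\QQ$, over $\RR$, or over any other formally real field. The same holds for stable and for topological rectifiability. On the way, we construct a polynomial embedding whose real complement has a fundamental group with unsolvable word problem. As an application, we show that linearizability of $\GG_m$-actions on affine spaces is undecidable over these fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be a field of characteristic zero. A closed embedding $\varphi\colon\AA^d\to\AA^n$ is \textit{rectifiable} over $\KK$ if some $\KK$-automorphism of $\AA^n$ takes its image to a coordinate subspace. The Embedding Problem, one of the basic questions on affine spaces, asks which embeddings have this property; see~\cite{Kr}.

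All embeddings are rectifiable when $(d,n)=(1,2)$ \cite{AM,Suz} and when $n\ge 2d+2$ \cite{Ka,Sr}. On the other hand, Shastri~\cite{Sh} realized knots by embeddings $\AA^1\to\AA^3$, which are therefore not rectifiable over~$\RR$. A nonrectifiable embedding $\AA^3\to\AA^4$ over $\CC$ is given in the recent preprint~\cite{OAI}. Deciding rectifiability of a particular embedding is often difficult. Explicit rectifications and unresolved examples can be found in~\cite{FD}, and a motivic invariant designed for this purpose is proposed in~\cite{WW}. It is thus natural to ask whether a general decision procedure exists.

For smooth knots the answer is known. Haken~\cite{Ha} found an algorithm recognizing the unknot in~$S^3$, while Nabutovsky and Weinberger~\cite{NW} proved that there is none for knots of dimension at least~$3$. The latter theorem does not transfer to algebraic embeddings by approximation. Indeed, a polynomial approximation of a knot generally has complex double points, and topological triviality provides no rectifying automorphism. The undecidability results on automorphisms and embeddings in \cite{Po,KC} concern varieties that depend on the input. To our knowledge, the question for embeddings of affine spaces has remained open.

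In this paper we answer it over all formally real fields. For every sufficiently large~$n$, we construct a computable sequence of embeddings $\AA^{n-2}\to\AA^n$ over~$\QQ$ such that each of them either is rectifiable over $\QQ$ or has a real complement with nonabelian fundamental group, and no algorithm tells which case occurs (see Theorem~\ref{thm_main}). Hence rectifiability is undecidable, and so are its stable and topological versions. Moreover, the degree of a rectifying automorphism admits no computable bound. Combining this with a construction of Asanuma~\cite{As2}, we find that linearizability of $\GG_m$-actions is undecidable as well.

The general scheme goes back to Adian, Rabin, and Novikov and is also used in~\cite{NW}; see~\cite{Po2} for a survey. One starts with a group having unsolvable word problem and alters one relation by means of a word~$w$, so that the group collapses exactly when $w=1$. Our task is to perform this with affine spaces of fixed dimension and to convert a proof of $w=1$ into a polynomial automorphism. The main tools are $\GG_a$-actions that preserve a given subvariety of codimension two. They allow us to show that algebraic counterparts of several surgeries, including Zeeman's twist-spinning~\cite{Ze}, again yield affine spaces after stabilization.

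In~\S\,\ref{sec_prel} we fix terminology and collect auxiliary facts. In~\S\,\ref{sec_actions} we construct the required $\GG_a$-actions. In~\S\,\ref{sec_word} we produce a knot with unsolvable word problem, and in~\S\,\ref{sec_twist} we turn loops in its complement into embeddings. The main results are deduced in~\S\,\ref{sec_main}.

\section{Preliminaries}\label{sec_prel}

\subsection{General notation and conventions}

Unless another field is mentioned, varieties and morphisms are defined over~$\QQ$. The algebra of regular functions on $V$ is $\OO(V)$, and $V(\RR)$ carries the Euclidean topology. We abbreviate ``locally nilpotent derivation'' to LND.

The letters $v,\Phi,\Psi$ stand for columns of length two and $a$ for a row of length two. We put $v^\perp=(-v_2,v_1)$ and write $(v)$ for the ideal generated by $v_1,v_2$. For a continuous map $v$ to $\RR^2\setminus\{0\}$, its winding number is a homomorphism $\wind v$ from the fundamental group to~$\ZZ$. Paths are composed from right to left, and $[g,h]=ghg^{-1}h^{-1}$.

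\subsection{Stably trivial varieties}

For affine schemes $V,V'$, we write $V\sim V'$ if $V\times\AA^l\simeq V'\times\AA^{l'}$ for some $l,l'$. We call $V$ \textit{stably trivial} if $V\sim\Spec\QQ$. In this case $V$ is smooth and geometrically irreducible, and $V(\RR)$ is contractible.

The following result is \cite[Theorem~3.4]{As1} combined with the Quillen--Suslin theorem.

\begin{theorem}[Asanuma]\label{thm_As}
Let $V\to T$ be a flat affine morphism of finite type. Suppose there are $l,d$ such that $V_t\times\AA^l\simeq\AA^d$ over the residue field of every scheme point $t\in T$. If $T$ is an affine space, then $V\times\AA^m\simeq T\times\AA^{m'}$ over $T$ for some $m,m'$. Consequently, if $T$ is stably trivial then so is~$V$.
\end{theorem}

Given a matrix $L$ and a column $g$ over $\OO(V)$, let $V(L,g)$ be the scheme of pairs $(x,y)$ with $x\in V$ and $L(x)y=g(x)$.

\begin{lemma}\label{lem_linear}
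If $L$ and $L'$ have the same image and $g-g'$ belongs to it, then $V(L,g)\sim V(L',g')$. If $L$ is surjective, then $V(L,g)\sim V$.
\end{lemma}

\begin{proof}
Triangular changes of variables identify $\{Ly+L'y'=g\}$ with the product of either scheme and an affine space. For the second claim, take the identity matrix for~$L'$.
\end{proof}

\subsection{Knots}

\begin{definition}
A \textit{knot} is a pair $(X,\Phi)$ where $X$ is stably trivial and $\Phi\colon X\to\AA^2$ is a morphism whose scheme-theoretic zero fiber $Z$ is stably trivial of codimension two. Its \textit{exterior} is
\[
E=\{(x,a)\in X\times\AA^2\mid a\Phi(x)=1\},
\]
and its \textit{group} is $\Pi=\pi_1(E(\RR))$.
\end{definition}

To \textit{stabilize} a knot means to multiply $X$ by an affine space. After stabilization, both $X$ and $Z$ become affine spaces. As $E\to X\setminus Z$ is an $\AA^1$-bundle, we have $\Pi=\pi_1((X\setminus Z)(\RR))$. The complement of $Z(\RR)$ in its tubular neighborhood is homotopy equivalent to a circle. A \textit{meridian} is an element of $\Pi$ given by a loop in this complement with $\wind\Phi=1$, joined to the base point by some path.

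\begin{example}[The trefoil]\label{ex_trefoil}
By~\cite{Sh}, the map $\varkappa(t)=(t^3-3t,\,t^4-4t^2,\,t^5-10t)$ is a closed embedding whose image $K\subset\AA^3$ has the trefoil as its real locus. By Serre's theorem, a smooth curve in $\AA^3$ with trivial canonical bundle is a complete intersection. So $K$ is the zero fiber of a knot $(\AA^3,\Psi)$. We denote its exterior, its group, and a meridian by $E_0$, $\Pi_0$, and~$\mu_0$. There is a surjection $\Pi_0\to\PSL_2(\ZZ)$ taking $\mu_0$ to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.
\end{example}

\begin{lemma}\label{lem_Rees}
Let $(X,\Phi)$ be a knot, let $T$ be stably trivial, and let $L$ be a $2\times2$ matrix over $\OO(T)$ whose value at each point is zero or invertible. Then
\[
\{(t,x,v)\in T\times X\times\AA^2\mid\Phi(x)=L(t)v\}
\]
is smooth over $T$ and forms a knot together with the map~$v$.
\end{lemma}

\begin{proof}
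Smoothness follows from the Jacobian criterion, since $d\Phi$ has rank two along~$Z$. Each fiber over $T$ is a base change of $X$ or of $Z\times\AA^2$, so Theorem~\ref{thm_As} applies. The zero fiber of $v$ is $T\times Z$.
\end{proof}

\subsection{Algebraic loops}

An \textit{edge} in a variety $V$ is a morphism $\theta\colon\AA^1\to V$, regarded as leading from $\theta(0)$ to~$\theta(1)$. Form the $2$-complex with vertex set $V(\QQ)$ and with these edges, attaching one $2$-cell along each constant edge and one $2$-cell for each morphism $\AA^2\to V$, along its restrictions to the sides of the unit square. Edge paths in this complex are called \textit{algebraic paths}, and its fundamental group is denoted by $\pa(V)$. Restricting edges to $[0,1]$ defines a homomorphism $\pa(V)\to\pi_1(V(\RR))$. We denote an algebraic loop and its classes in both groups by the same letter.

\begin{lemma}\label{lem_loops}
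\textup{(a)} One has $\pa(V\times V')=\pa(V)\times\pa(V')$ and $\pa(\AA^m)=1$.

\textup{(b)} In the exterior of a knot, every real path between rational points is homotopic to an algebraic path.
\end{lemma}

\begin{proof}
(a) The square $(\theta(\lambda),\theta'(\lambda\lambda'))$ decomposes an edge $(\theta,\theta')$ into edges along the factors, and the square $(\theta(\lambda),\theta'(\lambda'))$ interchanges such edges. For $\AA^m$, use the squares $\lambda'\theta(\lambda)$.

(b) We may assume that $X$ is an affine space. A general line through a given point of $X\setminus Z$ misses~$Z$. Hence a path in $(X\setminus Z)(\RR)$ is homotopic to a broken line with rational vertices whose segments span lines disjoint from~$Z$. These lines lift to~$E$, and the ends of the lifts can be joined inside fibers of $E\to X\setminus Z$.
\end{proof}

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{lem_matrix}
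Let $R$ be a $\QQ$-algebra and let $I=(v)=(v')$ be a prime ideal such that $I/I^2$ is free of rank two and $(R/I)^\times=\QQ^\times$. Let $\varepsilon\in R$ be either $1$ or a nonzero nonunit modulo~$I$. If $v'\equiv v\bmod\varepsilon$, then $v'=Uv$ for some $U\in\GL_2(R)$ with $U\equiv1\bmod\varepsilon$.
\end{lemma}

\begin{proof}
Since $I\cap(\varepsilon)=\varepsilon I$, we have $v'=U_0v$ for a matrix $U_0\equiv1\bmod\varepsilon$. Modulo $I$, its determinant is a constant $c\ne0$, and $c=1$ unless $\varepsilon=1$. Thus $\det U_0-c=-\varepsilon\, v'^{\perp}b$ for some column~$b$. The matrix $U=U_0+\varepsilon\, b\,v^\perp$ satisfies $Uv=v'$ and $\det U=\det U_0+\varepsilon\, v'^\perp b=c$.
\end{proof}

\begin{lemma}\label{lem_glue}
Let $\mathcal U,\mathcal T$ be open subsets of a manifold $\mathcal M$ such that $\partial\,\mathcal U\subseteq\mathcal T$, both $\mathcal U$ and $\mathcal U\cap\mathcal T$ are connected, and the base point lies in $\mathcal U\cap\mathcal T$. Suppose that homomorphisms $\psi_0\colon\pi_1(\mathcal M)\to G$ and $\psi_1\colon\pi_1(\mathcal U)\to G$ agree on $\pi_1(\mathcal U\cap\mathcal T)$. Then some homomorphism $\pi_1(\mathcal M)\to G$ agrees with $\psi_1$ on loops in $\mathcal U$ and with $\psi_0$ on loops in $(\mathcal M\setminus\mathcal U)\cup\mathcal T$.
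\end{lemma}

\begin{proof}
The sets $\mathcal U$ and $(\mathcal M\setminus\mathcal U)\cup\mathcal T$ form an open cover with intersection $\mathcal U\cap\mathcal T$. Glue the principal $G$-bundles defined on them by $\psi_1$ and~$\psi_0$.
\end{proof}

\section{Additive group actions preserving a knot}\label{sec_actions}

\subsection{Moving the special fiber}

The variety $\{\Phi(x)=sv\}$ is the deformation of a knot to its normal bundle. The next proof uses $\GG_a$-actions on it that preserve $\{v=0\}$ and move the divisor $\{s=0\}$.

\begin{proposition}\label{prop_W}
For every knot $(X,\Phi)$ and every $c\in\QQ$, the variety
\[
W_c=\{(x,v,a)\in X\times\AA^2\times\AA^2\mid\Phi(x)=(av-c)v\}
\]
forms a knot together with the map~$v$.
\end{proposition}

\begin{proof}
The zero fiber of $v$ is $Z\times\AA^2$, so it suffices to show that $W_c$ is stably trivial. We may assume $X=\AA^n$. Put $Y=\{(x,s,v)\mid\Phi(x)=sv\}$. This variety is stably trivial by Lemma~\ref{lem_Rees}, and $\OO(Y)=\OO(X)[s,I/s]$ where $I=(\Phi)$. Moreover, $W_c=\{av=s+c\}\subset Y\times\AA^2$.

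Fix a geometric point $z\in Z$ and choose general rational linear coordinates $(x',b,b')\in\AA^{n-2}\times\AA^1\times\AA^1$. Then $x'\colon Z\to\AA^{n-2}$ is finite and flat, its fiber through $z$ is reduced by Bertini's theorem, and $b$ separates the points of this fiber. Let $P(x',b)$ be the characteristic polynomial of $b|_Z$ and let $\delta(x')$ be its discriminant, so that $\delta(z)\ne0$. After inverting~$\delta$, we get $I=(P,\,b'-Q(x',b))$ for some~$Q$. Putting $f=P/s$ and $f'=(b'-Q)/s$, we obtain
\[
\OO(Y)_\delta=\QQ[x']_\delta[b,s,f,f']/(P-sf),\qquad (v)_\delta=(f,f').
\]
The rules $b\mapsto f$, $s\mapsto\partial P/\partial b$, and $x',f,f'\mapsto0$ define an LND of this algebra. Multiplying it by a large power of $\delta$ gives an LND $\partial$ of~$\OO(Y)$. It preserves the ideal~$(v)$, which is prime and does not contain~$\delta$. On $\{v=0\}=Z\times\AA^1$ it induces $g\,\partial/\partial s$, where $g\in\OO(X)$ and $g(z)\ne0$.

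Choose finitely many such LNDs $\partial_1,\dots,\partial_m$ whose functions $g_i$ have no common zero on~$Z$. The automorphism $\exp(\lambda_1\partial_1)\cdots\exp(\lambda_m\partial_m)$ of $\OO(Y)[\lambda_1,\dots,\lambda_m]$ preserves~$(v)$ and takes $s$ to $s+\sum\lambda_ig_i$ modulo~$(v)$. Therefore Lemma~\ref{lem_linear} yields
\[
W_c\sim\Bigl\{av-\sum\lambda_ig_i=s+c\Bigr\}\sim Y,
\]
where the second relation holds because $v_1,v_2,g_1,\dots,g_m$ generate the unit ideal of~$\OO(Y)$.
\end{proof}

Given a stably trivial variety $T$, a function $h\in\OO(T)$, and $N\ge1$, define
\[
\mathcal W_N(T,h)=\{(x,y,v,a^{(1)},\dots,a^{(N)})\mid\Psi(y)=h(x)\,\eta\, v\},\qquad
\eta=\prod_{i=1}^N(a^{(i)}v)^{2^{i-1}},
\]
where $x\in T$, $y\in\AA^3$, and $\Psi$ is as in Example~\ref{ex_trefoil}.

\begin{corollary}\label{cor_W}
The variety $\mathcal W_N(T,h)$ is stably trivial.
\end{corollary}

\begin{proof}
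Start with the knot $\{\Psi(y)=h(x)v\}$ given by Lemma~\ref{lem_Rees} and apply Proposition~\ref{prop_W} with $c=0$ a total of $N$ times.
\end{proof}

\subsection{Approximate translations}

On $\mathcal W_N(T,h)$ we consider the matrix and the function
\[
A=\begin{pmatrix}v_1&-a^{(N)}_2\\ v_2&a^{(N)}_1\end{pmatrix},\qquad\tau=\det A=a^{(N)}v.
\]

\begin{proposition}\label{prop_slide}
Let $h\in\OO(\AA^n)$ and $k\ge1$. If $N$ is large enough, then for some $l$ there is an automorphism $\alpha$ of $\OO(\mathcal W_N(\AA^n,h)\times\AA^n\times\AA^l)$ such that
\[
\alpha(\tau)=\tau,\qquad\alpha(A)\equiv A\bmod\tau^{k+1},\qquad\alpha(x)\equiv x+\mathbf t\bmod\tau^{k+1},
\]
where $\mathbf t$ denotes the coordinates on the second factor.
\end{proposition}

\begin{proof}
\textit{Step}~1. Put $\mathcal A=\QQ[y,s,v,\zeta]/(\Psi(y)-sv)$. Choose $\chi\in\QQ[y]$ with $\chi(\varkappa(t))=t$ and put $\vartheta=\chi(y)+s\zeta$. For $\beta\in\Aut(\AA^3)$, set
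\[
\xi^\beta=\bigl(\beta(y)-\beta(\varkappa(\vartheta))\bigr)/s.
\]
The triples $(\Psi(y),\vartheta-\chi(y))$ and $\beta(y)-\beta(\varkappa(\vartheta))$ both generate the ideal of the graph of $\varkappa$ in $\QQ[y,\vartheta]$. Hence $\mathcal A=\QQ[\vartheta,\xi^\beta,s]$ is a polynomial ring in five variables.

We claim that for every geometric point of $\Spec\mathcal A$ with $s=0$ and $v\ne0$ there are $\beta$ and $q\in\QQ[\vartheta,\xi^\beta]\cap(v)$ such that $q$ does not vanish at this point. The point is given by $y_0\in K$ and a vector $\xi_0$ not tangent to $K$ at~$y_0$, and $\xi^\beta$ takes the value $d\beta(\xi_0)$ there. Take a rational linear form $\ell$ that vanishes neither at $\xi_0$ nor at the leading coefficient of~$\varkappa$. Put $\beta(y)=y+\ell(y)^2u$ for a general rational $u\in\ker\ell$. The line through $\beta(y_0)$ with direction $d\beta(\xi_0)$ is the image under $\beta$ of the parabola $y_0+t\xi_0-t^2\ell(\xi_0)^2u$. Each point of $K\setminus\{y_0\}$ lies on this parabola for at most one~$u$, so for general $u$ none does. Thus $d\beta(\xi_0)$ is the direction neither of a secant nor of the tangent of $\beta(K)$ at~$\beta(y_0)$. It also differs from the asymptotic direction of~$\beta(K)$, which is~$u$.

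On the other hand, on $\{v=0\}$ the vector $\xi^\beta$ is a multiple of
\[
\bigl(\beta\varkappa(\vartheta')-\beta\varkappa(\vartheta)\bigr)/(\vartheta'-\vartheta),\quad\text{where }\vartheta'=\chi(y).
\]
This polynomial vector vanishes nowhere, and its leading coefficient in $\vartheta'$ is constant. So it defines a morphism $\AA^1\times\mathbb P^1\to\AA^1\times\mathbb P^2$ over the $\vartheta$-line. Its image is closed and consists of the secant, tangent, and asymptotic directions. A suitable equation of the cone over this image is the required~$q$.

Choose finitely many such pairs $(\beta_i,q_i)$ so that the $q_i$ have no common zero on $\{s=0,\ v\ne0\}$. By the Nullstellensatz,
\begin{equation}\label{eq_null}
(av)^j\equiv\sum c_iq_i\bmod s\quad\text{for some }j\ge1\text{ and }c_i\in\mathcal A[a].
\end{equation}

\textit{Step}~2. Put $\mathcal R=\mathcal A[x,\varepsilon]/(s-\varepsilon h(x))$. For each $i$, this is the polynomial ring $\QQ[\vartheta,\xi^{\beta_i},x,\varepsilon]$. Introduce $n$-tuples of variables $\mathbf r_i$. Let $\alpha_i$ be the automorphism of $\mathcal R[\mathbf r]$ that takes $x$ to $x+q_i\mathbf r_i$ and fixes $\vartheta,\xi^{\beta_i},\varepsilon,\mathbf r$. Since $q_i\in(v)$, it preserves~$(v)$. Modulo $\varepsilon$ we have $s=0$, so $\alpha_i$ fixes $\mathcal A$ modulo~$\varepsilon$. Hence the product $\alpha$ of all the $\alpha_i$ satisfies
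\begin{equation}\label{eq_cong}
\alpha^{\pm1}(f)\equiv f\ \ (f\in\mathcal A),\qquad\alpha^{\pm1}(x)\equiv x\pm\sum q_i\mathbf r_i\pmod\varepsilon.
\end{equation}
Lemma~\ref{lem_matrix} gives $\alpha(v)=Uv$ with an invertible $U\equiv1\bmod\varepsilon$. We extend $\alpha$ to the variables $a^{(1)},\dots,a^{(N)}$ by $\alpha(a^{(i)})=a^{(i)}U^{-1}$. Then $\alpha$ fixes every $a^{(i)}v$, and \eqref{eq_cong} holds for all $f\in\mathcal A'=\mathcal A[a^{(1)},\dots,a^{(N)}]$. Let $D$ bound the degrees in $\mathbf r$ of the images under $\alpha^{\pm1}$ of $x$ and of the generators $y,s,v,\zeta,a^{(i)}$ of~$\mathcal A'$. Neither $D$ nor $j$ depends on~$N$.

\textit{Step}~3. Suppose $2^{N-1}\ge jD+j+k+1$. Imposing the $\alpha$-invariant relation $\varepsilon=\eta$, we obtain an automorphism of $\mathcal B[\mathbf r]$, where $\mathcal B=\OO(\mathcal W_N(\AA^n,h))[\zeta]$. Extend it to $\mathcal B[\tau^{-1}][\mathbf r,\mathbf t]$ by fixing~$\mathbf t$. Put $a=a^{(N)}$ in~\eqref{eq_null} and define $\mathbf r_i'$ by
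\[
\mathbf r_i=\tau^{-j}c_i\mathbf t+\tau^{k+1}\mathbf r'_i .
\]
Then $\mathcal B'=\mathcal B[\mathbf t,\mathbf r']$ is a polynomial ring over~$\mathcal B$, and $\tau^j\mathbf r_i$ has entries in~$\mathcal B'$. As $\tau^{2^{N-1}}$ divides~$\eta$, relations \eqref{eq_null} and \eqref{eq_cong} give
\[
\alpha^{\pm1}(f)-f\in\tau^{j+k+1}\mathcal B'\ \ (f\in\mathcal A'),\qquad
\alpha^{\pm1}(x)-(x\pm\mathbf t)\in\tau^{k+1}(\mathcal B')^n.
\]
In particular, $\alpha^{\pm1}(\mathbf r_i')-\mathbf r_i'=-\tau^{-j-k-1}(\alpha^{\pm1}(c_i)-c_i)\,\mathbf t$ has entries in~$\mathcal B'$. Thus $\alpha$ restricts to an automorphism of $\mathcal B'$ with the required properties.
\end{proof}

\section{A knot with unsolvable word problem}\label{sec_word}

\subsection{Adjoining commuting loops}

We need relations that hold in $\pa$, and not only in the topological fundamental group. They are supplied by the following version of twist-spinning.

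\begin{proposition}\label{prop_commute}
Let $(X,\Phi)$ be a knot with exterior~$E$, group~$\Pi$, and meridian~$\mu$, and let $\ell_1,\dots,\ell_r\in\pa(E)$. Let $k\ge1$ and let $\rho\colon\Pi\to G$, $\rho_0\colon\Pi_0\to G$ be group homomorphisms. Suppose that $\rho_0(\mu_0)=\rho(\mu)^{-k}$, that this element centralizes $\rho(\Pi)$, and that each $\rho(\ell_i)$ centralizes $\rho_0(\Pi_0)$. Then there are a knot with exterior $E'$ and group~$\Pi'$, a morphism $\iota\colon E\to E'$, and a homomorphism $\rho'\colon\Pi'\to G$ such that:

\textup{(a)} $\iota_*\mu$ is a meridian and $\rho'\circ\iota_*=\rho$;

\textup{(b)} every element of $\rho_0(\Pi_0)$ equals $\rho'(\ell)$ for some $\ell\in\pa(E')$ that commutes with all $\iota_*\ell_i$ in $\pa(E')$.
\end{proposition}

\begin{proof}
\textit{Step}~1: \textit{the knot}. By Lemma~\ref{lem_loops}(a) we may stabilize freely, so let $X$ be an affine space. Represent each $\ell_i$ by a loop with at least three edges. Adding variables, we arrange that the vertices of these loops, apart from their common base point, become distinct and that in the new variables all vertices are affinely independent and all edges are linear. Then the images in $X$ of the edges form a closed curve $\Gamma\subset X\setminus Z$ such that $\Gamma(\RR)$ is a connected graph whose fundamental group is generated by the~$\ell_i$.

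Choose an open semialgebraic neighborhood $\mathcal N\subseteq(X\setminus Z)(\RR)$ of $\Gamma(\RR)$ that deformation retracts onto it~\cite{DK}. Let $Q$ be the sum of the squares of a finite set of equations of~$\Gamma$. On the closed set $X(\RR)\setminus\mathcal N$, the function $1/Q$ is bounded by $M(1+|x|^2)^M$ for some integer~$M$; see \cite[Proposition~2.6.2]{BCR}. Put $h=1-M(1+|x|^2)^MQ$. Then $h|_\Gamma=1$, $h\le1$ on $X(\RR)$, and $\{h>0\}\subseteq\mathcal N$. Let $\Omega$ be the component of $\{h>0\}$ containing~$\Gamma(\RR)$. By construction, $\rho(\pi_1(\Omega))$ centralizes~$\rho_0(\Pi_0)$.

Take $N$ as in Proposition~\ref{prop_slide}, put $\mathcal W=\mathcal W_N(X,h)$, and define
\[
X'=\{\Phi(x)=\tau A^kv'\}\subset\mathcal W\times\AA^2 .
\]
The image of the matrix $\tau A^k$ contains all columns divisible by~$\tau^{k+1}$, and the same holds for $\alpha(\tau A^k)$. Hence Proposition~\ref{prop_slide} and Lemma~\ref{lem_linear} give
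\[
X'\sim\{\Phi(x+\mathbf t)=\tau A^kv'\}\subset\mathcal W\times X\times\AA^2.
\]
Taking $x+\mathbf t$ as new coordinates on the middle factor, we see from Lemma~\ref{lem_Rees} and Corollary~\ref{cor_W} that $X'$ is stably trivial, of the same dimension as~$\mathcal W$. The zero fiber of $v'$ is $\mathcal W_N(Z,h|_Z)$. Thus $(X',v')$ is a knot.

\textit{Step}~2: \textit{the loops}. Choose a line $y(t)=y_0+t\xi_0$ that meets $K$ only at $t=0$ and is not tangent to it. Rescaling~$\xi_0$, we assume that $y([0,1])$ lies in a tubular neighborhood $\mathcal T_0$ of~$K(\RR)$. Write $\Psi(y(t))=t\,v(t)$. Then $v(t)$ is unimodular, so $a(t)v(t)=1$ for a polynomial row~$a(t)$. We take $(y(1),a(1))$ as the base point of $E_0$ and represent $\mu_0$ by a loop in~$\mathcal T_0$.

Define $\iota$ at $(x,\mathbf a)\in E$ by
\[
y=y(h(x)),\quad v=v(h(x)),\quad a^{(i)}=a(h(x)),\quad v'=A^{-k}\Phi(x),\quad\mathbf a'=\mathbf aA^k.
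\]
Here $\tau=\eta=1$, so this is a morphism $E\to E'$. The first four formulas define a morphism $X\to X'$, along which $A\colon X(\RR)\to\SL_2(\RR)$ is null-homotopic. Therefore $\iota_*\mu$ is a meridian.

Over $\{h=1\}$, we may replace $(y(1),a(1))$ in these formulas by any point $(y,a)\in E_0$, with $v=\Psi(y)$. This extends $\iota$ to a morphism
\begin{equation}\label{eq_product}
(E\cap\{h=1\})\times E_0\to E'.
\end{equation}
The $\ell_i$ lie in the first factor. By Lemma~\ref{lem_loops}, every element of $\Pi_0$ is represented by an algebraic loop in the second factor, and the image of this loop commutes with all $\iota_*\ell_i$ in~$\pa(E')$.

\textit{Step}~3: \textit{the homomorphism}. Put $m=\rho(\mu)$. First consider the real manifold
\[
\mathcal M_1=\{(x,A,v')\mid\Phi(x)=\det(A)A^kv',\ v'\ne0\},
\]
where $A$ runs over all $2\times2$ matrices. Its open subset $\{\det A>0\}$ is $(X\setminus Z)(\RR)\times\GL_2^+(\RR)$, with fundamental group $\Pi\times\ZZ$, and $x\in Z$ on its boundary. Where $x$ lies in a tubular neighborhood of $Z(\RR)$, the homomorphism $(g,i)\mapsto\rho(g)m^{-ki}$ agrees with $m^{\wind v'}$; here we move the base point along the path defining~$\mu$. By Lemma~\ref{lem_glue}, it extends to a homomorphism $\pi_1(\mathcal M_1)\to G$. Let $\psi_0$ be the pullback of the latter to $\mathcal M=\{v'\ne0\}\subset X'(\RR)$.

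Now consider the open subsets of $\mathcal M$
\[
\mathcal U=\{x\in\Omega,\ a^{(i)}v>0\text{ for all }i\},\qquad\mathcal T=\{y\in\mathcal T_0\}.
\]
On $\partial\,\mathcal U$ we have $h\eta=0$ and hence $y\in K$. The map $(x,y)$ makes $\mathcal U$ a bundle over $\Omega\times(\AA^3\setminus K)(\RR)$ with contractible fibers. Indeed, the positive numbers $a^{(i)}v$ are arbitrary, they determine~$v$, and each $a^{(i)}$ then runs over a line. Thus $\pi_1(\mathcal U)=\pi_1(\Omega)\times\Pi_0$, and $\mathcal U\cap\mathcal T$ is connected with fundamental group $\pi_1(\Omega)\times\langle\mu_0\rangle$. As the first column of $A$ is a positive multiple of $\Psi(y)$ on~$\mathcal U$, we have $\psi_0(g,\mu_0^i)=\rho(g)m^{-ki}$. So Lemma~\ref{lem_glue} applies to $\psi_0$ and $\psi_1(g,g_0)=\rho(g)\rho_0(g_0)$ and yields~$\rho'$.

Since $0<h\le1$ on~$\Omega$, the real image of $\iota$ lies over $(\mathcal M\setminus\mathcal U)\cup\mathcal T$, whence $\rho'\iota_*=\psi_0\iota_*=\rho$. The loops coming from the second factor in~\eqref{eq_product} lie over~$\mathcal U$, and $\rho'$ equals $\rho_0$ on them.
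\end{proof}

\subsection{Choice of the groups}

Let $\mathsf F$ be the free group of rank two. By Mihailova's theorem \cite{Mi}, \cite[Ch.~IV, \S\,4]{LS}, there is a finitely generated subgroup $J\subset\mathsf F\times\mathsf F$ with unsolvable membership problem. We fix such a subgroup for the rest of the paper.

\begin{proposition}\label{prop_word}
There are a knot with exterior~$E$, group~$\Pi$, and meridian~$\mu$, and an algorithm assigning to each $g\in\mathsf F\times\mathsf F$ an algebraic loop $w_g$ in~$E$, such that:

\textup{(a)} if $g\in J$, then $w_g=1$ in $\pa(E)$;

\textup{(b)} if $g\notin J$, then $\mu$ and $w_g\mu w_g^{-1}$ freely generate a free subgroup of~$\Pi$.
\end{proposition}

\begin{proof}
Let $\Delta$ be the triangle group of type $(2,3,7)$, that is, the quotient of $\PSL_2(\ZZ)$ by the normal closure of the seventh power of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. It is perfect and contains a copy of~$\mathsf F$. Hence the natural map $\Pi_0\to\Delta\times\ZZ$ is onto, and the seventh power of the image of $\mu_0$ is central. Take two copies $H_1,H_2$ of $\Delta\times\ZZ$, with images $m_1,m_2$ of $\mu_0$ and with copies $\mathsf F_1,\mathsf F_2$ of~$\mathsf F\subset\Delta$. Let $H_3=\PSL_2(\ZZ)$ and let $m_3\in H_3$ be the image of~$\mu_0$. Put $m=m_1$ and form the amalgamated products
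\begin{align*}
G_2&=H_1*_{\mathsf F_1\times\ZZ}(\mathsf F_1\times H_2),&&\text{where }m^{-7}=m_2,\\
G_3&=G_2*_{J\times\ZZ}(J\times H_3),&&\text{where }m^{-49}=m_3 .
\end{align*}
Here $J\subset\mathsf F_1\times\mathsf F_2\subset G_2$. The element $m^{49}$ is central in~$G_2$. There is a homomorphism $\deg\colon G_2\to\ZZ$ that is trivial on both copies of $\Delta$ and has $\deg m=1$. Therefore $J$ and $m^{49}$ do generate a direct product $\Lambda=J\times\ZZ$.

Apply Proposition~\ref{prop_commute} to the trefoil with $G=G_2$ and $k=7$. We use the surjections $\Pi_0\to H_1$ and $\Pi_0\to H_2$, and algebraic loops mapping to free generators of~$\mathsf F_1$. This gives a knot with exterior~$E_2$, a homomorphism $\rho_2$ of its group to $G_2$ taking a meridian to~$m$, and a homomorphism $\mathsf F\times\mathsf F\to\pa(E_2)$ whose composition with $\rho_2$ is the inclusion of $\mathsf F_1\times\mathsf F_2$.

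Apply the proposition again with $G=G_3$, $k=49$, the surjection $\Pi_0\to H_3$, and the loops corresponding to generators of~$J$. Fix $z\in H_3\setminus\langle m_3\rangle$. We obtain a knot with a homomorphism $\rho\colon\Pi\to G_3$ such that $\rho(\mu)=m$, a homomorphism $g\mapsto\tilde g$ from $\mathsf F\times\mathsf F$ to $\pa(E)$ with $\rho(\tilde g)=g$, and an element $\tilde z\in\pa(E)$ with $\rho(\tilde z)=z$ that commutes with $\tilde g$ for all $g\in J$. The loop $w_g=[\tilde z,\tilde g]$ satisfies~(a).

Suppose $g\notin J$, so that $g\notin\Lambda$. Put $x=\rho(w_g\mu w_g^{-1})$ and let $i\ne0$. Then
\[
x^i=z\,g\,z^{-1}(g^{-1}m^ig)\,z\,g^{-1}z^{-1}.
\]
If $49\nmid i$, then $\deg$ shows that neither $m^i$ nor $g^{-1}m^ig$ lies in~$\Lambda$. If $49\mid i$, then $g^{-1}m^ig=m^i$, and $z^{-1}m^iz\in H_3\setminus\Lambda$ because $\langle m_3\rangle$ is malnormal in~$H_3$. In either case, $x^i$ is a reduced word of $G_3$ that begins with $zg$ and ends with $g^{-1}z^{-1}$. Similarly, $z^{-1}m^iz$ is a reduced word that begins and ends in $H_3\setminus\Lambda$. Hence every product $x^{i_1}m^{j_1}x^{i_2}\cdots x^{i_r}$ with nonzero exponents has reduced length at least five, and so is not a power of~$m$. As $m$ has infinite order, this proves~(b).
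\end{proof}

\section{Twisting a meridian}\label{sec_twist}

Throughout this section, $(X,\Phi)$ is a knot with exterior~$E$, group~$\Pi$, and meridian~$\mu$. Our goal is the following result.

\begin{proposition}\label{prop_twist}
There are an integer $n$ and an algorithm assigning to each algebraic loop $w$ in $E$ a closed embedding $\varphi_w\colon\AA^{n-2}\to\AA^n$ such that:

\textup{(a)} if $w=1$ in $\pa(E)$, then $\varphi_w$ is rectifiable over~$\QQ$;

\textup{(b)} if $\mu$ and $w\mu w^{-1}$ freely generate a free subgroup of~$\Pi$, then $\pi_1(\RR^n\setminus\varphi_w(\RR^{n-2}))$ is nonabelian.
\end{proposition}

\subsection{A link with two components}\label{subsec_link}

Put
\[
Y=\{(x,r,s,v)\mid\Phi(x)=rs\,v\},\qquad B=\{v=0\},\qquad B'=\{r=0,\ v_2=2\}.
\]
By Lemma~\ref{lem_Rees}, $(Y,v)$ is a knot. The subvarieties $B,B'$ are smooth, disjoint, and of codimension two. We stabilize $X$ so that $Z$ and $Y$ become affine spaces and then multiply it by one more line. Thus $Y=\AA^m\times\AA^1$, and $B,B'$ are invariant under translations along the last factor.

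Let $F\subset Y\times\AA^2$ be the exterior of $(Y,v)$, and let $F^\circ\subset F$ be the complement of the preimage of~$B'$. We use the subvariety
\[
C=F\cap\{s=0\}=\{(z,r,v,a)\mid z\in Z,\ av=1\}
\]
and denote its inclusion into $F$ by~$\gamma_0$. Abstractly, $C$ is a hypersurface in the affine space $S=Z\times\AA^5$. The base point is $p=(0,1,(1,1)^{\mathsf T},(1,0))\in C$.

Let us describe $\pi_1(F^\circ(\RR))$. The real locus of $F\cap\{r=1\}$ is cut by the hypersurface $\{s=0\}$, which is homotopy equivalent to a circle, into two parts homotopy equivalent to~$E(\RR)$. So its fundamental group is $\Pi_+=\Pi*_{\langle\mu\rangle}\overline\Pi$, where $\overline\Pi$ is a second copy of $\Pi$ and $\mu$ generates the fundamental group of the real locus of $C\cap\{r=1\}$. The two copies come from the embeddings of $E$ as $\{r=1,\ s=\pm1\}$. By Lemma~\ref{lem_loops}(b), their base points can be joined to $p$ by algebraic paths in the appropriate homotopy classes. Hence an algebraic loop $w$ in $E$ gives algebraic loops $w,\overline w$ in~$F^\circ$.

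Next, the real locus of $F^\circ\cap\{r=0\}$ has two components. The one with $v_2<2$ has fundamental group~$\langle\mu\rangle$, and the other is contractible. Therefore
\begin{equation}\label{eq_pi}
\pi_1(F^\circ(\RR))=(\Pi_+*_{\langle\mu\rangle}\Pi_-)*\langle\mu'\rangle,
\end{equation}
where $\Pi_-$ is the fundamental group of $\{r<0\}$. For $\mu'$ we take the boundary of the rectangle with vertices $(r,v_2)=(\pm1,1),(\pm1,3)$ in the plane $\{z=0,\ v_1=1,\ a=(1,0)\}\subset C$. It is an algebraic loop in~$F^\circ$, and $\mu'=1$ in~$\pa(F)$. The same decomposition shows that $\pi_1((C\cap F^\circ)(\RR))$ is free on $\mu,\mu'$.

\subsection{Lifting paths to automorphisms}

For a $\QQ$-algebra $R$, let $\mathcal G(R)$ be the group of $R$-automorphisms of $Y_R\times\AA^2$ of the form
\[
(y,a)\mapsto(\alpha(y),\,aU(y)^{-1}),\qquad\text{where }U\in\GL_2(\OO(Y_R))\text{ and }v\circ\alpha=Uv.
\]
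They preserve the function $av$ and hence act on~$F$. Let $\mathcal G^\circ(R)$ be the subgroup where $\alpha$ preserves~$B'$. In this subsection, $(H,\mathcal H)$ is either $(F,\mathcal G)$ or $(F^\circ,\mathcal G^\circ)$.

The next proof combines the shears of~\cite{Wi} with the use of monic polynomials familiar from the Quillen--Suslin theorem.

\begin{lemma}\label{lem_lift}
Every morphism $\theta\colon\AA^d\to H$ has a lift, that is, an element $D\in\mathcal H(\OO(\AA^d))$ with $D(0)=1$ and $D(\lambda)\theta(0)=\theta(\lambda)$.
\end{lemma}

\begin{proof}
Write the removed set, $B$ or $B\cup B'$, as $\Sigma\times\AA^1$. Let $(\theta_0,\theta_1)$ be the components of $\theta$ in $Y=\AA^m\times\AA^1$, and let $(y_0,y_1)$ be the coordinates there. Choose a rational vector $u$ such that the line through $\theta_0(0)$ with direction $u$ misses the projective closure of~$\Sigma$. There is a polynomial $f$ that is invariant under translations along~$u$, vanishes on~$\Sigma$, and has $f(\theta_0(0))\ne0$. After a linear change of the variables $\lambda=(\lambda',\lambda_d)$, the leading coefficient of $f\circ\theta_0$ in $\lambda_d$ is constant. Apply the shear $y_0\mapsto y_0+\lambda_d^Mf(y_0)u$ with $M$ large, and then a translation of~$y_1$. We may now assume that $\theta_1=\lambda_d$ and that the leading coefficient of $\theta_0$ in $\lambda_d$ is a nonzero constant multiple of~$u$.

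Pass to the coordinates $\xi=y_0-\theta_0(\lambda',y_1)$ and~$y_1$. An equation of $\Sigma$ whose leading form does not vanish at $u$ becomes monic in~$y_1$, up to a scalar. Hence $\AA^{d-1}\times\Sigma\times\AA^1$ has closed image under the projection to $(\lambda',\xi)$. This image is disjoint from $\{\xi=0\}$, so some polynomial $q(\lambda',\xi)$ vanishes on it and satisfies $q(\lambda',0)=1$. The automorphism $(\xi,y_1)\mapsto(\xi,y_1-\lambda_dq)$ fixes $\Sigma\times\AA^1$ pointwise and takes $(\theta_0,\theta_1)$ to $(\theta_0(\lambda',0),0)$.

By induction on~$d$, some family of automorphisms of $Y$ preserving each component of $\Sigma\times\AA^1$ makes $(\theta_0,\theta_1)$ constant. It extends to an element of $\mathcal H(\OO(\AA^d))$ by Lemma~\ref{lem_matrix} with $\varepsilon=1$. The remaining component $a$ of $\theta$ is then made constant by an automorphism $a\mapsto a+c(\lambda)(av)v^\perp$. Thus $\theta(\lambda)=D_1(\lambda)p_1$ for a fixed point~$p_1$, and $D(\lambda)=D_1(\lambda)D_1(0)^{-1}$ is a lift.
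\end{proof}

Let $\ell=\theta_r^{\pm1}\cdots\theta_1^{\pm1}$ be an algebraic loop in $H$ based at~$p$. Choose lifts $D_i$ of its edges and put $\hat\ell(\lambda)=D_r(\lambda)^{\pm1}\cdots D_1(\lambda)^{\pm1}$. Then $\hat\ell(0)=1$ and $\hat\ell(1)p=p$. We call $\lambda\mapsto\hat\ell(\lambda)p$, $0\le\lambda\le1$, the \textit{trace} of~$\hat\ell$. Running the factors one after another shows that this trace is homotopic to~$\ell$ in~$H(\RR)$. For the same reason, the trace of a pointwise product of such paths is homotopic to the product of their traces.

\begin{lemma}\label{lem_stab}
If $\ell=1$ in $\pa(H)$, then there is $\check\ell\in\mathcal H(\QQ[\lambda])$ with $\check\ell(0)=1$, $\check\ell(1)=\hat\ell(1)$, and $\check\ell(\lambda)p=p$.
\end{lemma}

\begin{proof}
Consider the groupoid with objects $H(\QQ)$ whose morphisms from $x$ to $x'$ are the elements of $\mathcal H(\QQ)$ taking $x$ to~$x'$, two of them being identified if they are joined by a polynomial path of such elements. Assign to an edge with lift $D$ the class of~$D(1)$. It does not depend on the lift, because $D(\lambda)^{-1}D'(\lambda)$ fixes the initial point for any other lift~$D'$. A constant edge gets the identity. If $D$ is a lift of a morphism $\AA^2\to H$, then
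\[
D(\lambda,0),\quad D(1,\lambda)D(1,0)^{-1},\quad D(0,\lambda),\quad D(\lambda,1)D(0,1)^{-1}
\]
are lifts of the four sides, and both routes around the square give~$D(1,1)$. So the assignment respects all relations of $\pa(H)$, and the class of $\hat\ell(1)$ is trivial.
\end{proof}

\subsection{Description of the construction}

Put $R=\OO(S)$, $e=a_1v_1(1-v_2^2/4)\in R$, and $R'=R[1/(e(1-e))]$. The functions $v_1$, $v_2$, and $v_2-2$ are invertible on $C'=C\cap\Spec R'$.

Define $\Theta\colon Z\times\AA^6\to C\cap F^\circ$ by $\Theta(z,u_0,\dots,u_5)=(z,r,v,a)$, where
\begin{gather*}
U=\begin{pmatrix}1&0\\u_4&1\end{pmatrix}\begin{pmatrix}1&u_3\\0&1\end{pmatrix}\begin{pmatrix}1&0\\u_2&1\end{pmatrix}\begin{pmatrix}1&u_1\\0&1\end{pmatrix},\\
v=U(1,1)^{\mathsf T},\qquad a=(1-u_0,u_0)U^{-1},\qquad r=1+u_5(v_2-2).
\end{gather*}
Then $\Theta(0)=p$. Let $D$ be a lift of $\Theta$ in~$\mathcal G^\circ$. For a point of $C'$, the parameters
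\[
u_1=v_1-1,\quad u_2=(v_2-1)/v_1,\quad u_3=(1-v_1)/v_2,\quad u_4=1-v_2
\]
move the vector $(1,1)$ around the rectangle with vertices $(1,1)$, $(v_1,1)$, $(v_1,v_2)$, $(1,v_2)$. Using only the first two of them and solving for $z,u_0,u_5$, we get a morphism $\mathbf u\colon C'\to Z\times\AA^6$ with $\Theta\circ\mathbf u=\gamma_0$. Using all four, with $z=0$, $u_5=0$, and a suitable~$u_0$, we get a morphism $\mathbf u'$ with $\Theta\circ\mathbf u'=p$. Extend both to $\Spec R'$ and put $\delta=D(\mathbf u)$ and $\nu(\lambda)=D(\lambda\mathbf u')$.

Now let $w$ be an algebraic loop in~$E$. Consider the algebraic loops $b=[w,\mu']$ and $c=[\overline w,\mu']$ in~$F^\circ$, and define elements of $\mathcal G^\circ(R'[\lambda])$ by
\begin{equation}\label{eq_omega}
\omega=\hat b\,\nu\,\hat b^{-1}\,\hat c\,\nu^{-1}\hat c^{-1},\qquad\sigma=\delta\,\omega\,\delta^{-1}.
\end{equation}
Then $\sigma(0)=1$, and $\sigma(1)\gamma_0=\gamma_0$ on~$C'$.

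We clear denominators as in Quillen's patching argument \cite{Qu,BCW}. For $i=0,1$, the automorphism $\sigma(i+\lambda)\sigma(i)^{-1}$ and its inverse are the identity modulo~$\lambda$. Hence, for large~$M$, they are defined over $R[\lambda]$ once $\lambda$ is replaced by $e^M(1-e)^M\lambda$. Put $\varepsilon=1-(1-e^{M+1})^M$. Then
\begin{equation}\label{eq_beta}
\beta_0=\sigma(\varepsilon)\in\mathcal G^\circ(R[1/(1-e)]),\qquad
\beta_1=\sigma(\varepsilon)\sigma(1)^{-1}\in\mathcal G^\circ(R[1/e]),
\end{equation}
and $\beta_0\equiv1\bmod e$. The morphisms $\beta_0\gamma_0$ and $\beta_1\gamma_0$ agree on~$C'$, so they define a morphism
\[
\gamma_w\colon C\to F.
\]
The scheme-theoretic preimages of $B'$ under $\gamma_w$ and $\gamma_0$ coincide. As $e$ vanishes on this preimage, the two morphisms agree on it.

\begin{lemma}\label{lem_trivial}
One has $\gamma_w=\beta\gamma_0$ for some $\beta\in\mathcal G(R)$. If $w=1$ in $\pa(E)$, then one can take $\beta\in\mathcal G^\circ(R)$.
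\end{lemma}

\begin{proof}
The loops $b,c$ are always trivial in $\pa(F)$, since $\mu'$ is. If $w=1$, they are trivial in $\pa(F^\circ)$. Let $\mathcal H$ be $\mathcal G$ or $\mathcal G^\circ$, respectively, and take $\check b,\check c$ from Lemma~\ref{lem_stab}. The path
\[
\sigma'(\lambda)=\delta\,\check b(\lambda)\,\nu(1)\,\check b(\lambda)^{-1}\check c(\lambda)\,\nu(1)^{-1}\check c(\lambda)^{-1}\delta^{-1}
\]
satisfies $\sigma'(0)=1$, $\sigma'(1)=\sigma(1)$, and $\sigma'(\lambda)\gamma_0=\gamma_0$ on~$C'$. Define $\beta_0',\beta_1'$ from $\sigma'$ as in~\eqref{eq_beta}, with its own exponent~$M$. Then $\beta_0\beta_0'^{-1}=\beta_1\beta_1'^{-1}$. This element is defined both over $R[1/(1-e)]$ and over $R[1/e]$, so it belongs to~$\mathcal H(R)$. It takes $\gamma_0$ to~$\gamma_w$.
\end{proof}

\begin{lemma}\label{lem_class}
There are signs $i,j\in\{\pm1\}$ such that $(\gamma_w)_*\mu$ is conjugate in $\pi_1(F^\circ(\RR))$ to
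$\mu\,(b\mu^ib^{-1}c\mu^{-i}c^{-1})^j$.
\end{lemma}

\begin{proof}
Represent $\mu$ by the circle $z=0$, $r=1$, $a=v^{\mathsf T}=(\cos\phi,\sin\phi)$. On it, $e=0$ exactly when $v_1=0$, and $e=1$ exactly when $v_2=0$. At a point $q$ of any of the four remaining open arcs we have $\gamma_w(q)=\sigma(q,\varepsilon(q))q$. This formula still defines a continuous loop if $\varepsilon$ is replaced by any real function for which $\varepsilon/e^M$ and $(1-\varepsilon)/(1-e)^M$ are continuous. Such functions form a convex set, so we may assume that $\varepsilon$ is locally constant outside small intervals, one in each arc. Thus our loop is obtained from the circle by inserting, forwards or backwards at one point $q$ of each arc, the loop
\[
\lambda\mapsto\sigma(q,\lambda)q=\delta(q)\,\omega(q,\lambda)\,p.
\]
Since $u_5=0$ along the circle, the trace of $\nu(q,\cdot)$ lies in $C\cap\{r=1\}$. Its class is given by the winding number of the rectangle above, so it is $\mu^{\pm1}$ if $v_1,v_2<0$ and trivial otherwise. By~\eqref{eq_omega}, three of the inserted loops are null-homotopic, and the fourth is the image of $b\mu^ib^{-1}c\mu^{-i}c^{-1}$ under~$\delta(q)$. Finally, $D(\lambda\mathbf u(q))$ is an isotopy from the identity to $\delta(q)$ that keeps $p$ in $C\cap\{r=1\}$. So $\delta(q)$ contributes only a conjugation by a power of~$\mu$.
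\end{proof}

\subsection{The resulting embedding}

Put $V=Y\times\AA^2\times S$ and $t=av-1$. From now on, $r,s,v,a$ denote the functions on the factor $Y\times\AA^2$. For a morphism $\gamma\colon C\to F$, its graph is a smooth subvariety of the smooth hypersurface $\{t=0\}\subset V$. Let $I_\gamma$ be its ideal, and consider the affine modification (see~\cite{KZ})
\[
X(\gamma)=\Spec\OO(V)[I_\gamma/t],\qquad Z(\gamma)=\{r=0,\ v_2=2\}\subset X(\gamma).
\]
Locally on $V$, if $t,f_1,\dots,f_l$ is a regular sequence generating~$I_\gamma$, then $X(\gamma)$ is given by the equations $f_i=ty_i$. Hence $X(\gamma)$ is smooth and coincides with $V$ where $t\ne0$, and its divisor $\{t=0\}$ is a bundle of affine spaces over~$C$.

\begin{proof}[Proof of Proposition~\ref{prop_twist}]
The ideal $I_{\gamma_0}$ is generated by $t$, $s$, and the differences between the coordinates on $S$ and suitable functions on $Y\times\AA^2$. Putting $s'=s/t$, we get
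\[
X(\gamma_0)\simeq S\times\{\Phi(x)=rs'(av-1)v\}.
\]
The fibers of the last factor over the $(r,s')$-plane are $Z\times\AA^4$ when $rs'=0$. Otherwise, rescaling $v$ and $a$ identifies them with base changes of the variety $W_1$ from Proposition~\ref{prop_W}. The family is flat, being cut out by two equations with fibers of codimension two. By Theorem~\ref{thm_As}, for some $l,n$ there is an isomorphism $X(\gamma_0)\times\AA^l\simeq\AA^n$ under which $r$ is a coordinate. On the hyperplane $\{r=0\}$, the function $v_2-2$ is visibly a coordinate. So the isomorphism can be chosen to take $Z(\gamma_0)\times\AA^l$ to a coordinate subspace~$\AA^{n-2}$.

For every $w$, Lemma~\ref{lem_trivial} provides an automorphism of $V$ that fixes $t$ and takes the graph of $\gamma_0$ to that of~$\gamma_w$. Hence $X(\gamma_w)\simeq X(\gamma_0)$. Both graphs meet $B'\times\AA^2\times S$ transversally and in the same subvariety. By the local equations above, $Z(\gamma_w)$ and $Z(\gamma_0)$ are the same modification of $B'\times\AA^2\times S$. Thus the inclusion
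\[
Z(\gamma_w)\times\AA^l\subset X(\gamma_w)\times\AA^l
\]
is a closed embedding $\varphi_w\colon\AA^{n-2}\to\AA^n$.

This embedding is computable from~$w$. The lifts of the edges of $b,c$ are found by exhaustive search. The morphism $\gamma_w$ and a presentation of $X(\gamma_w)$ are then obtained by elimination. Finally, the isomorphisms with $\AA^n$ and $\AA^{n-2}$, which are known to exist, are found by exhaustive search.

(a) If $w=1$, then the automorphism given by Lemma~\ref{lem_trivial} preserves~$B'$. It identifies the pairs $(X(\gamma_w),Z(\gamma_w))$ and $(X(\gamma_0),Z(\gamma_0))$, so $\varphi_w$ is rectifiable.

(b) Put $x=w\mu w^{-1}$ and $y=x\mu x^{-1}$ in~$\Pi$, and let $i,j$ be as in Lemma~\ref{lem_class}. The subgroup $\langle\mu,y\rangle$ is free of rank two, and both $(\mu,y^i)$ and $(\mu,\mu^jy^i)$ are bases of it. Let $G$ be the amalgamated product of $\Pi$ and $\overline\Pi$ over this subgroup, defined by
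\[
\overline\mu=\mu,\qquad\overline y^{\,i}=\mu^jy^i.
\]
It contains $\Pi$ and hence is nonabelian. Using~\eqref{eq_pi}, define a surjection $\psi\colon\pi_1(F^\circ(\RR))\to G$ as the natural map on~$\Pi_+$, as $\mu^{\wind v}$ on~$\Pi_-$, and by $\psi(\mu')=\mu$. Then $\psi(b\mu b^{-1})=y$ and $\psi(c\mu c^{-1})=\overline y$. By Lemma~\ref{lem_class}, $\psi$ kills~$(\gamma_w)_*\mu$.

The manifold $(X(\gamma_w)\setminus Z(\gamma_w))(\RR)$ is the union of its parts $\{t\ge0\}$ and $\{t\le0\}$. Their common boundary is a bundle of affine spaces over $(C\cap F^\circ)(\RR)$, so its fundamental group is generated by $\mu,\mu'$. The first part maps to $(Y\setminus(B\cup B'))(\RR)$ by a homotopy equivalence, which induces $(\gamma_w)_*$ on the boundary. On this part we take the homomorphism~$\psi$. Let $\psi'=\wind(r,v_2-2)$. Lemma~\ref{lem_class} gives $\psi'((\gamma_w)_*\mu)=0$. Since $\gamma_w$ is transversal to~$B'$, we may choose the sign so that $\psi'((\gamma_w)_*\mu')=1$. On the second part we take the homomorphism $g\mapsto\psi((\gamma_w)_*\mu')^{\psi'(g)}$. The two homomorphisms agree on $\mu$ and~$\mu'$. By van Kampen's theorem, the fundamental group of the complement maps onto~$G$.
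\end{proof}

\section{Main results}\label{sec_main}

\subsection{The Embedding Problem}

Combining Propositions~\ref{prop_word} and~\ref{prop_twist} and multiplying by affine spaces, we obtain

\begin{theorem}\label{thm_main}
There is an integer $n_0$ such that for every $n\ge n_0$ an algorithm assigns to each $g\in\mathsf F\times\mathsf F$ a closed embedding $\varphi_g\colon\AA^{n-2}\to\AA^n$ over $\QQ$ with the following properties.

\textup{(a)} If $g\in J$, then $\varphi_g$ is rectifiable over~$\QQ$.

\textup{(b)} If $g\notin J$, then $\pi_1(\RR^n\setminus\varphi_g(\RR^{n-2}))$ is nonabelian.
\end{theorem}

An embedding $\varphi$ is \textit{stably rectifiable} if $\varphi\times\mathrm{id}_{\AA^l}$ is rectifiable for some~$l$. It is \textit{topologically rectifiable} if a homeomorphism of $\RR^n$ takes its real image to a linear subspace.

\begin{corollary}\label{cor_main}
Let $n\ge n_0$ and let $\KK$ be a formally real field. For closed embeddings $\AA^{n-2}\to\AA^n$ with rational coefficients, each of the following properties is algorithmically undecidable: rectifiability over~$\KK$, stable rectifiability over~$\KK$, and topological rectifiability.
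\end{corollary}

\begin{proof}
If $g\in J$, then $\varphi_g$ has all three properties. By Tarski's transfer principle, (stable) rectifiability over $\KK$, and hence over a real closure of~$\KK$, implies the same property over~$\RR$. So each of the three properties forces the real complement to have fundamental group~$\ZZ$, and therefore implies $g\in J$. Membership in $J$ is undecidable.
\end{proof}

\begin{corollary}
For $n\ge n_0$, there is no computable function $f$ such that every embedding $\AA^{n-2}\to\AA^n$ of degree $d$ that is rectifiable over $\QQ$ can be rectified by a real automorphism of degree at most~$f(d)$.
\end{corollary}

\begin{proof}
The inverse of an automorphism of degree $D$ has degree at most~$D^{n-1}$. Hence the existence of a real rectifying automorphism of degree at most $D$ is decidable by Tarski's theorem. Such an $f$ would then decide membership in~$J$.
\end{proof}

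The next result follows from Proposition~\ref{prop_word} by stabilization, since $w_g=1$ in $\Pi$ exactly when $g\in J$.

\begin{corollary}
For every sufficiently large $n$, there is a closed embedding $\AA^{n-2}\to\AA^n$ over $\QQ$ whose real complement has a fundamental group with unsolvable word problem.
\end{corollary}

\subsection{The Linearization Problem}

\begin{corollary}
Let $n\ge2n_0-1$ and let $\KK$ be a formally real field. No algorithm decides whether a $\GG_m$-action on $\AA^n$ defined over $\QQ$ is linearizable over~$\KK$. Likewise, no algorithm decides whether an automorphism of $\AA^n$ defined over $\QQ$ is conjugate in $\Aut(\AA^n_\KK)$ to $\diag(2,\frac12,\frac12,1,\dots,1)$.
\end{corollary}

\begin{proof}
We use the construction from~\cite{As2}. Let $I\subset\QQ[x]$ be the ideal of the image $Z_g\subset\AA^{n_0}$ of~$\varphi_g$. Put $Y_g=\Spec\QQ[x][s,I/s]$, where $\GG_m$ acts on $s$ with weight $1$ and on $x$ trivially. As in Step~1 of the proof of Proposition~\ref{prop_slide}, the substitution $x=\varphi_g(\vartheta)+s\xi$ identifies $Y_g\times\AA^{n_0-2}$ with~$\AA^{2n_0-1}$. So we get a computable action on $\AA^n\simeq Y_g\times\AA^l$, trivial on the second factor.

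If $g\in J$, this action is linearizable over $\QQ$ with weights $(1,-1,-1,0,\dots,0)$. Conversely, suppose that it is linearizable over $\KK$, and hence over~$\RR$. Its weights are then the same, as one sees in the tangent space at a fixed point. The categorical quotient is $\AA^{n_0}\times\AA^l$, and the image of the fixed locus in it is $Z_g\times\AA^l$. For the linear action, this pair is an affine space with a coordinate subspace. Thus $\varphi_g$ is stably rectifiable over~$\RR$, and $g\in J$.

For the last claim, consider the automorphism given by $2\in\GG_m$. Its powers are Zariski dense in~$\GG_m$, so a conjugation that makes it linear also linearizes the action.
\end{proof}

\begin{remark}
We have not estimated $n_0$. Since our obstruction to rectifiability comes from real points, the results say nothing about algebraically closed fields.
\end{remark}

\end{document}
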